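\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vU}{\mathbf{U}}
\newcommand{\vV}{\mathbf{V}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vJ}{\mathbf{J}}
\newcommand{\vA}{\mathbf{A}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
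\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Large self-similar compressible flows]{On the existence of large forward
self-similar solutions to the compressible Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the isentropic Navier--Stokes system on the whole space of dimension two or
three, started from a state invariant under its scaling. We show that a forward
self-similar weak solution exists for every adiabatic exponent $\gamma>1$ and every such
state that is of class $C^2$, with positive density, away from the origin. Neither
smallness nor symmetry is required. The proof treats dilations as shifts of logarithmic
time and has two parts. (i) The energy relative to the far field obeys a bound
independent of the approximation. (ii) Density oscillations satisfy a damped inequality
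on a time axis unbounded in the past, and therefore vanish. In dimension two, and in
dimension three if $\gamma>3$, the density and the velocity are locally bounded at every
positive time.
\end{abstract}

\keywords{Navier--Stokes system, compressible fluid, self-similar solution, large data}
\maketitle
\tableofcontents

\section{Introduction}

Scale invariant initial states mark the limit of perturbation theory for the equations of
viscous flow. They look the same under any magnification, so neither a short time nor a
small region makes them small. The first question about them is the following:

\begin{quotation}
\emph{Does every scale invariant initial state, however large, give rise to a scale
invariant solution?}
\end{quotation}

For \emph{incompressible} flows in three dimensions, Jia and \v Sver\'ak \cite{JS14} gave
a positive answer for data that are locally H\"older continuous away from the origin.
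Other constructions are due to Korobkov and Tsai \cite{KT} and to Bradshaw and Tsai
\cite{BT}. Large self-similar flows have since become a main tool in the study of
non-uniqueness, see \cite{JS15}, \cite{ABC}.

Much less is known for \emph{compressible} flows. Guo and Jiang \cite{GJ} excluded
self-similar solutions of finite energy for the one-dimensional isothermal system. The
closest existence result known to us is that of Germain and Iwabuchi \cite{GI}, who
constructed small, radially symmetric, forward self-similar solutions of the heat
conducting system. To our knowledge, the question above has remained open for large or
non-symmetric data.

We answer it for the \emph{isentropic Navier--Stokes system} in $\R^d$, $d=2,3$:
\begin{gather}
\partial_t\rho+\Div(\rho\vu)=0,\label{E1}\\
\partial_t(\rho\vu)+\Div(\rho\vu\otimes\vu)+\nabla p(\rho)=\Div\bS(\nabla\vu),
\qquad p(\rho)=\rho^\gamma,\quad\gamma>1,\label{E2}\\
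\bS(\nabla\vu)=\mu\Big(\nabla\vu+\nabla^t\vu-\frac2d\Div\vu\,\mathbb I\Big)
+\lambda\Div\vu\,\mathbb I,\qquad\mu>0,\quad\lambda\ge0.\label{E3}
\end{gather}
A constant in front of $\rho^\gamma$ can be removed by rescaling the density. With
$\alpha=1/\gamma$ and $\beta=(1+\alpha)/2$, the system is invariant under
\begin{equation}\label{scal}
(\rho,\vu)(t,x)\mapsto\big(\ell^{\alpha}\rho,\ \ell^{1-\beta}\vu\big)(\ell t,\ell^\beta x),
\qquad\ell>0.
\end{equation}

Invariant data have infinite mass and infinite energy. They lie outside the finite energy
theory of Lions \cite{Li} and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}, which
assumes $\gamma>3/2$ in three dimensions. They are not covered either by the recent
extension to $\gamma>4/3$ on the torus by Hong, Peng and Zhu \cite{HPZ}; see also Liu and
Zhang \cite{LZ}. Moreover, in the absence of uniqueness, a solution with invariant data
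need not itself be invariant.

Our starting point is the work of Breit, Feireisl and Hofmanov\'a \cite{BFH} on randomly
forced compressible fluids. They obtain solutions invariant in law under time shifts from
two properties:
\begin{itemize}
\item {\bf A bound that forgets the data.} A suitably modified energy satisfies a damped
inequality, which confines the dynamics to a fixed set.
\item {\bf Compactness without an initial time.} The defect measuring density
oscillations satisfies a damped inequality on a time axis unbounded in the past, and so
it vanishes. In the deterministic setting this argument is due to Feireisl and
Petzeltov\'a \cite{FP} and Feireisl \cite{Fe03}.
\end{itemize}
In the variable $\tau=\log t$, the dilations \eqref{scal} are time shifts, self-similar
solutions are stationary, and the initial time is $\tau=-\infty$. We show that both
properties have counterparts in this setting, see Theorems \ref{thm:bound} and
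\ref{thm:comp}. Together they give the existence result, Theorem \ref{thm:main}.

The singular pressure on which the bounds of \cite{BFH} rest is not available here, since
it breaks the scaling. The damping comes from the dilation itself, at the rate
$d\beta-1$ for the energy and $d\beta-\alpha$ for the oscillations. Two difficulties
remain. First, the damping of the energy has to dominate the transfer of energy from a far
field of arbitrary size. We achieve this with the relative energy of \cite{FJN} and a far
field cut off at a large radius, a device used for incompressible flows in \cite{BT}.
Second, oscillations could enter from spatial infinity, where their total size is not
known to be finite. In Section \ref{s:damp} we show that their possible growth is slower
than their damping.

The local part of the compactness proof uses known tools. These are the effective viscous
flux of Lions \cite{Li}, the oscillation defect of Feireisl \cite{Fe01}, and the weighted
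pressure estimates developed for steady flows in \cite{PS}, \cite{FSW}, \cite{JZ},
\cite{PW}. The last of these allow us to reach every $\gamma>1$.

Section \ref{sec:fr} contains the definitions and the statements. The uniform bounds are
proved in Section \ref{sec:est} and compactness in Section \ref{sec:co}. The self-similar
solution is constructed in Section \ref{sec:cs}, and its regularity is studied in Section
\ref{sec:reg}. The approximate problem is solved in the Appendix.

\section{Mathematical framework and main results}\label{sec:fr}

\subsection{Scaling and initial data}

Throughout the paper,
\[
k=d\beta-\alpha,\qquad\sigma=d\beta-1,\qquad\nu=2\mu\Big(1-\frac1d\Big)+\lambda .
\]
Note that $\sigma>0$, $k=\sigma+1-\alpha$ and $\nu\ge\mu$. We write $B_L$ for the ball of
radius $L$ centered at the origin, and
$(\Div(\mathbf a\otimes\mathbf b))_i=\partial_j(a_ib_j)$. The initial data are invariant
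under \eqref{scal}. More precisely, we assume
\begin{equation}\label{data}
\begin{gathered}
\rho_0(x)=|x|^{-\frac2{\gamma+1}}\rho_0\Big(\frac x{|x|}\Big),\qquad
\vu_0(x)=|x|^{-\frac{\gamma-1}{\gamma+1}}\vu_0\Big(\frac x{|x|}\Big),\\
\rho_0,\ \vu_0\ \text{are of class }C^2\text{ on the unit sphere},\qquad\rho_0>0.
\end{gathered}
\end{equation}
A self-similar solution has the form
\begin{equation}\label{ss}
\rho(t,x)=t^{-\alpha}\vr(y),\qquad\vu(t,x)=t^{\beta-1}\vU(y),\qquad y=x/t^\beta .
\end{equation}
With $\vV=\vU-\beta y$, the system \eqref{E1}--\eqref{E2} becomes
\begin{gather}
\Div(\vr\vV)+k\vr=0,\label{P1}\\
\Div(\vr\vU\otimes\vV)+(k+\beta-1)\vr\vU+\nabla p(\vr)=\Div\bS(\nabla\vU).\label{P2}
\end{gather}

\subsection{Far field and relative energy}

Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and set
\[
r=\chi+(1-\chi)\rho_0,\qquad\vU_*=\big(1-\chi(\cdot/R_0)\big)\vu_0,\qquad
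\vV_*=\vU_*-\beta y .
\]
As $\|\nabla\vU_*\|_{L^\infty}\le CR_0^{-1/\beta}$, we may fix $R_0\ge1$ so large that
\begin{equation}\label{small}
4d\gamma\,\|\nabla\vU_*\|_{L^\infty}\le\min\{\sigma,1-\alpha\}.
\end{equation}
From now on, constants may depend on $d,\gamma,\mu,\lambda$, the data and $R_0$.

Let $P(\vr)=\vr^\gamma/(\gamma-1)$. The pair $(r,\vU_*)$ leaves the residuals
\[
g=\Div(r\vV_*)+kr,\qquad\vA=\vV_*\cdot\nabla\vU_*+(\beta-1)\vU_*+\nabla P'(r).
\]
By Euler's identity for homogeneous functions, $g=\Div(\rho_0\vu_0)$ and
$\vA=\vu_0\cdot\nabla\vu_0+\nabla P'(\rho_0)$ for $|y|>2R_0$. Since
$r\approx(1+|y|)^{-2/(\gamma+1)}$, it follows that
\begin{equation}\label{decay}
\begin{gathered}
|\vU_*|\lesssim r^{\frac{\gamma-1}2},\qquad|\nabla\vU_*|\lesssim r^\gamma,\qquad
|\nabla^2\vU_*|\lesssim r^{\frac{3\gamma+1}2},\qquad
|g|\lesssim r^{\gamma+1},\qquad|\vA|\lesssim r^{\frac{3\gamma-1}2},\\
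r^m\in L^1(\R^d)\iff m>d(\gamma+1)/2 .
\end{gathered}
\end{equation}
In particular, $r^{3\gamma}\in L^1$ because $\gamma>1$, whereas $r^\gamma\notin L^1$.

Given $(\vr,\vU)$, we write $\vw=\vU-\vU_*$, $z=\vr/r$, and
\[
\Pi=P(\vr)-P(r)-P'(r)(\vr-r)=r^\gamma\Pi_1(z),\qquad
\Pi_1(z)=\frac{z^\gamma-1-\gamma(z-1)}{\gamma-1}.
\]
We often use that $\Pi_1(z)\approx(z-1)^2$ for $0\le z\le2$ and
$\Pi_1(z)\approx z^\gamma$ for $z\ge2$. The relative energy, the dissipation and the
remainder are
\begin{gather*}
\cE=\int\Big(\frac12\vr|\vw|^2+\Pi\Big),\qquad\cD=\int\bS(\nabla\vw):\nabla\vw,\\
\cR=-\int\Big[\vr(\vw\cdot\nabla\vU_*)\cdot\vw+(\gamma-1)\Pi\Div\vU_*
+\vr\vA\cdot\vw+P''(r)g(\vr-r)\Big]+\cV .
\end{gather*}
Here $\cV=\int\Div\bS(\nabla\vU_*)\cdot\vw$ if $d=3$, and
$\cV=-\int\bS(\nabla\vU_*):\nabla\vw$ if $d=2$. The two expressions agree when $\vw$ has
compact support. For $\nabla\vw\in L^2(\R^d)$ we have
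$\cD=\mu\|\nabla\vw\|_{L^2}^2+(\nu-\mu)\|\Div\vw\|_{L^2}^2$.

\subsection{Dissipative profiles}

\begin{Definition}[Dissipative profile]\label{def:pr}
A pair $(\vr,\vU)$ on $\R^d$ is a \emph{dissipative profile} if:
\begin{enumerate}[(a)]
\item $\vr\ge0$, $\cE<\infty$, $\nabla\vw\in L^2(\R^d)$, and $\vw\in L^6(\R^3)$ if $d=3$;
\item \eqref{P1} and \eqref{P2} hold in the sense of distributions;
\item for every $B\in C^1[0,\infty)$ with $B'$ constant for large arguments,
\begin{equation}\label{ren}
\Div(B(\vr)\vV)+\big(\vr B'(\vr)-B(\vr)\big)\Div\vV+k\vr B'(\vr)=0
\end{equation}
in the sense of distributions;
\item $\sigma\cE+\cD\le\cR$.
\end{enumerate}
\end{Definition}

The integrals in $\cR$ converge absolutely, see Lemma \ref{l:rem}. Under \eqref{ss}, the
relative energy at time $t$ equals $t^\sigma\cE$, while the dissipation and the remainder
carry the factor $t^{\sigma-1}$. Thus (d) is the relative energy inequality of
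\cite{FJN}, taken with respect to the self-similar pair generated by $(r,\vU_*)$.

\subsection{Approximate problem}

Let $n\ge4$ be so large that $j=-\vV_*\cdot\vn>0$ on $\partial B_n$, where $\vn$ is the
outer normal. For $\delta>0$, $\ep=\delta^2$ and $\vartheta\in(0,1]$, we put
$\vJ=\vr\vV-\ep\nabla\vr$ and consider in $B_n$ the problem
\begin{gather}
\Div\vJ+k\vr=0,\qquad\vJ\cdot\vn|_{\partial B_n}=-jr,\qquad\vw|_{\partial B_n}=0,
\label{A1}\\
\vJ\cdot\nabla\vU+(\beta-1)\vr\vU+\nabla\big(p(\vr)+\delta\vr^2\big)
=\Div\bS(\nabla\vU_*)+\vartheta^{-1}\Div\bS(\nabla\vw).\label{A2}
\end{gather}
The boundary condition for the density is of the type used in \cite{CJN}. The parameter
$\vartheta$ serves only the fixed point argument in the Appendix. A solution is called
\emph{regular} if $\vr,\vw\in W^{2,q}(B_n)$ for all finite $q$ and $\vr>0$ on
$\Ov{B_n}$. To evaluate $\cE$, $\cD$ and $\cR$, we extend $(\vr,\vw)$ by $(r,0)$.

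\subsection{Main results}

\begin{Theorem}[Large self-similar solutions]\label{thm:main}
Let $d\in\{2,3\}$ and $\gamma>1$, and let $(\rho_0,\vu_0)$ satisfy \eqref{data}. Then
there exists a dissipative profile. The pair $(\rho,\vu)$ given by \eqref{ss} is
invariant under \eqref{scal}. It solves \eqref{E1}--\eqref{E3} in the sense of
distributions in $(0,\infty)\times\R^d$, and \eqref{E1} also in the renormalized sense.
For every $T>0$ and every ball $K$,
\[
\rho\in L^\infty(0,T;L^\gamma(K)),\quad\sqrt\rho\,\vu\in L^\infty(0,T;L^2(K)),\quad
\vu\in L^2(0,T;W^{1,2}(K)),
\]
and, as $t\to0+$,
\begin{equation}\label{init}
\rho(t)\to\rho_0\ \text{ in }L^\gamma(K),\qquad
(\sqrt\rho\,\vu)(t)\to\sqrt{\rho_0}\,\vu_0\ \text{ in }L^2(K).
\end{equation}
\end{Theorem}

The next two results contain the main steps of the proof.

\begin{Theorem}[Uniform boundedness]\label{thm:bound}
There are a constant $\cE_\infty$ and numbers $\delta_n\in(0,1/n]$ such that every
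regular solution of \eqref{A1}--\eqref{A2} with $\delta=\delta_n$ and
$\vartheta\in(0,1]$ satisfies
\begin{gather}
\cE+\cD+\int_{B_n}\Big[\delta\vr^2+\ep\big(P''(\vr)+\delta\big)|\nabla\vr|^2\Big]
\le\cE_\infty,\label{bound}\\
\sigma\cE+\cD\le\cR+\cE_\infty/n .\label{apen}
\end{gather}
\end{Theorem}

\begin{Theorem}[Compactness]\label{thm:comp}
Let $(\vr_n,\vU_n)$ be regular solutions of \eqref{A1}--\eqref{A2} in $B_n$ with
$\delta=\delta_n$ and $\vartheta=1$. Then, along a subsequence,
\[
\vr_n\to\vr\ \text{ strongly in }L^\gamma_\loc(\R^d),\qquad
\vU_n\to\vU\ \text{ weakly in }W^{1,2}_\loc(\R^d),
\]
and $(\vr,\vU)$ is a dissipative profile.
\end{Theorem}

The data \eqref{data} are singular at the origin. In the following cases the singularity
disappears at once.

\begin{Theorem}[Instantaneous regularization]\label{thm:reg}
Let $d=2$ and $\gamma>1$, or $d=3$ and $\gamma>3$. Then every dissipative profile
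satisfies $\vr\in L^\infty_\loc(\R^d)$ and $\vU\in W^{1,q}_\loc(\R^d)$ for all finite $q$.
\end{Theorem}

\begin{Remark}
We do not prove that the profile is unique or smooth, and we do not treat data with
vacuum or with jumps on the unit sphere.
\end{Remark}

\section{Uniform estimates}\label{sec:est}

In this section we prove Theorem \ref{thm:bound}.

\subsection{Relative energy balance}

Consider a regular solution. Volume integrals in this subsection are taken over $B_n$. We
multiply \eqref{A2} by $\vw$. Since
$\int(\vJ\cdot\nabla\vw)\cdot\vw=\frac k2\int\vr|\vw|^2$ and $k+2\beta-2=\sigma$, we get
\begin{equation}\label{kin}
\begin{split}
\frac{\cD}\vartheta+\frac\sigma2\int\vr|\vw|^2
={}&\int\big(p(\vr)+\delta\vr^2\big)\Div\vw-\int\vr(\vw\cdot\nabla\vU_*)\cdot\vw\\
&-\int\vr\big(\vA-\nabla P'(r)\big)\cdot\vw
+\ep\int(\nabla\vr\cdot\nabla\vU_*)\cdot\vw+\cV .
\end{split}
\end{equation}

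Next, we multiply $\Div(\vr\vV)+k\vr=\ep\Delta\vr$ by $\phi=P'(\vr)-P'(r)$. We use
$k\gamma-d\beta(\gamma-1)=\sigma$ together with
\[
\vr\phi=\gamma\Pi+rP''(r)(\vr-r),\qquad p(\vr)-p(r)=(\gamma-1)\Pi+rP''(r)(\vr-r).
\]
The result is
\begin{align*}
\Div\Big[\big(P(\vr)-P'(r)\vr\big)\vV&+p(r)\vV_*\Big]+p(\vr)\Div\vw
+\vr\vw\cdot\nabla P'(r)\\
&+\big[\sigma+(\gamma-1)\Div\vU_*\big]\Pi+P''(r)g(\vr-r)=\ep\phi\Delta\vr .
\end{align*}
On $\partial B_n$, the field under the first divergence has normal component $-j\Pi$, and
$\ep\partial_\vn\vr=-j(\vr-r)$. After integration, the boundary terms collected on the
left add up to $\int_{\partial B_n}j[\phi(\vr-r)-\Pi]$. This is non-negative because $P$
is convex. Therefore
\begin{equation}\label{pot}
\begin{split}
\int\Big[p(\vr)\Div\vw&+\vr\vw\cdot\nabla P'(r)+\big[\sigma+(\gamma-1)\Div\vU_*\big]\Pi
+P''(r)g(\vr-r)\Big]\\
&+\ep\int P''(\vr)|\nabla\vr|^2\le\ep\int\nabla P'(r)\cdot\nabla\vr .
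\end{split}
\end{equation}

Finally, testing \eqref{A1} with $2\vr$ gives
\begin{equation}\label{sq}
\int\vr^2\Div\vw+\int(d\beta-2\alpha+\Div\vU_*)\vr^2+2\ep\int|\nabla\vr|^2
=\int_{\partial B_n}j(2r\vr-\vr^2)\le\int_{\partial B_n}jr^2 .
\end{equation}
By \eqref{small}, $d\beta-2\alpha+\Div\vU_*\ge(1-\alpha)/2$.

We add \eqref{kin}, \eqref{pot} and $\delta$ times \eqref{sq}. The terms containing
$\Div\vw$ cancel. As $\ep/\delta=\delta$, the inequalities of Young and Poincar\'e bound
the two terms linear in $\ep\nabla\vr$ by
$\ep\delta\int|\nabla\vr|^2+C_n\delta(1+\cD)$. Hence
\begin{equation}\label{bal}
\sigma\cE+\cD+\int\Big[\frac{1-\alpha}2\delta\vr^2
+\ep\big(P''(\vr)+\delta\big)|\nabla\vr|^2\Big]\le\cR+C_n\delta(1+\cD),
\end{equation}
where $C_n$ depends neither on $\delta$ nor on $\vartheta$.

\subsection{Control of the remainder}

Let $\cR_L$ be the sum of the integrals over $\{|y|>L\}$ of the absolute values of the
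five integrands in $\cR$.

\begin{Lemma}\label{l:rem}
For every $\eta>0$ there is a bounded function $\omega_\eta$ on $[0,\infty)$, tending to
zero at infinity, such that every pair satisfying (a) of Definition \ref{def:pr} obeys
\[
\cR_L\le d\gamma\,\|\nabla\vU_*\|_{L^\infty(|y|>L)}\,\cE+\eta(\cE+\cD)+\omega_\eta(L).
\]
\end{Lemma}

\begin{proof}
The first two integrands give the first term on the right.

For $0\le h\le\Lambda$ and $z\ge0$,
\[
h|z-1|\le\eta\Pi_1(z)+C(\eta,\Lambda)h^2 .
\]
This holds for large $z$ because $\Pi_1$ is superlinear, and on a bounded range of $z$ by
Young's inequality. We take for $h$ a multiple of the bounded function $r^\gamma$. In
view of \eqref{decay},
\begin{equation}\label{r1}
|P''(r)g(\vr-r)|\le Cr^{2\gamma}|z-1|\le\eta\Pi+C_\eta r^{3\gamma}.
\end{equation}
Since $\vr r^{3\gamma-1}\le r^{3\gamma}+Cr^{2\gamma}|z-1|$, we also have
\begin{equation}\label{r2}
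\vr|\vA||\vw|\le C\vr r^{\frac{3\gamma-1}2}|\vw|
\le\eta\big(\vr|\vw|^2+\Pi\big)+C_\eta r^{3\gamma}.
\end{equation}
Recall that $r^{3\gamma}$ is integrable.

It remains to treat $\cV$. If $d=2$, then $\nabla\vU_*\in L^2(\R^2)$ by \eqref{decay},
and Young's inequality suffices. If $d=3$, the integrand is at most
$Cr^{(3\gamma+1)/2}|\vw|$. On $\{z\ge1/2\}$ it is covered by \eqref{r2}. On $\{z<1/2\}$
we have $r^\gamma\lesssim\Pi$, so the inequalities of H\"older and Sobolev give
\[
\int_{\{z<1/2,\ |y|>L\}}r^{\frac{3\gamma+1}2}|\vw|
\le C\,\cD^{1/2}\,\cE^{1/3}\Big(\int_{|y|>L}r^{\frac{7\gamma+3}3}\Big)^{1/2}.
\]
The last integral converges by \eqref{decay}. As $\frac12+\frac13<1$, Young's inequality
applies once more. The lemma follows after renaming $\eta$.
\end{proof}

Lemma \ref{l:rem} with $L=0$ and \eqref{small} yield
$|\cR|\le\frac\sigma2\cE+\frac14\cD+C$. We choose $\delta_n\le1/n$ with
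$C_n\delta_n\le1/n$. Since $n\ge4$, the balance \eqref{bal} gives first \eqref{bound} and
then \eqref{apen}. This proves Theorem \ref{thm:bound}.

\section{Compactness}\label{sec:co}

We turn to Theorem \ref{thm:comp}. We write $\ep_n=\delta_n^2$ and
$p_n=\vr_n^\gamma+\delta_n\vr_n^2$. Bounds on a given ball are understood for large $n$.

\subsection{Local energy estimates}

By \eqref{bound},
\begin{equation}\label{loc}
\vr_n|\vV_n|^2\ \text{and}\ p_n\ \text{are bounded in }L^1_\loc,\qquad
\|\ep_n\nabla\vr_n\|_{L^2(B_n)}^2\le\cE_\infty\delta_n\to0 .
\end{equation}
Moreover, $\vU_n$ is bounded in $W^{1,2}_\loc$. For $d=3$ this follows from Sobolev's
inequality. For $d=2$, recall that $\int_{\{z_n<1/2\}}r^\gamma\le C$ while
$r^\gamma\notin L^1$. There is thus a fixed ball in which $\vr_n\ge r/2$ on a set of
measure bounded below. On that set $\vw_n$ is bounded in $L^2$, and Poincar\'e's
inequality applies.

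Using \eqref{A1}, we rewrite \eqref{A2} as
\begin{equation}\label{mom}
\begin{gathered}
\Div(\vV_n\otimes\vJ_n)+\nabla p_n=\Div\bS(\nabla\vU_n)+\vf_n,\\
\vf_n=-(k+\beta-1)\vr_n\vU_n-\beta\vJ_n+\beta k\vr_ny .
\end{gathered}
\end{equation}
Equivalently,
\begin{equation}\label{mom2}
\Div\big(\vr_n\vV_n\otimes\vV_n+p_n\mathbb I\big)=\Div\mathbb G_n+\vf_n,\qquad
\mathbb G_n=\bS(\nabla\vU_n)+\ep_n\vV_n\otimes\nabla\vr_n .
\end{equation}
Here $\vf_n$ is bounded in $L^1_\loc$ and $\mathbb G_n$ is bounded in $L^{3/2}_\loc$.

\subsection{Pressure estimates}

\begin{Lemma}\label{l:pr}
There is $q>1$ such that $\vr_n|\vV_n|^2$, $p_n$, $\vJ_n$ and $\vV_n\otimes\vJ_n$ are
bounded in $L^q_\loc$.
\end{Lemma}

\begin{proof}
We begin with $\vr_n|\vV_n|^2$. If $d=2$, then $\vV_n$ is bounded in every $L^m_\loc$
with $m<\infty$, and any $q<\gamma$ will do.

Let $d=3$. Fix $L>0$ and $s\in(0,1)$ with $s>3-2\gamma$. Let
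$\zeta\in C_c^\infty(B_{L+2})$ equal $1$ on $B_{L+1}$. For $y_0\in B_L$, we test
\eqref{mom2} with
\[
\boldsymbol\varphi(y)=\zeta(y)\,\frac{y-y_0}{|y-y_0|^s}.
\]
Uniformly in $y_0$, this field is bounded in $L^\infty\cap W^{1,3}$, and its gradient is
bounded outside $B_{L+1}$. In $B_{L+1}$ the gradient is symmetric and satisfies
$\nabla\boldsymbol\varphi\ge(1-s)|y-y_0|^{-s}\mathbb I$. Consequently,
\[
\sup_{y_0\in B_L}\int_{B_{L+1}}\frac{\vr_n^\gamma}{|y-y_0|^s}\,dy\le C(L).
\]
By H\"older's inequality, the measure $1_{B_L}\vr_n\,dy$ gives mass at most $Ch^a$ to
every ball of radius $h$, where $a=3-(3-s)/\gamma\in(1,3)$.

We apply the trace inequality of Adams \cite{Ad}: if $a\in(1,3]$ and a measure
$\mathfrak m$ on $\R^3$ satisfies $\mathfrak m(B(y,h))\le\Lambda h^a$ for all balls, then
\[
\|v\|_{L^{2a}(\mathfrak m)}\le C(a,\Lambda)\|\nabla v\|_{L^2(\R^3)}
\quad\text{for all }v\in C^1_c(\R^3).
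\]
With $v=\zeta\vV_n$ we obtain $\int_{B_L}\vr_n|\vV_n|^{2a}\le C$. Hence
$\vr_n|\vV_n|^2=(\vr_n|\vV_n|^{2a})^{1/a}\vr_n^{1-1/a}$ is bounded in $L^q(B_L)$ for
$\frac1q=\frac1a+\frac1\gamma(1-\frac1a)<1$.

In both dimensions we may decrease $q$ so that $q<\min\{\gamma,3/2\}$. Then \eqref{mom2}
bounds $\nabla p_n$ in $W^{-1,q}(B_L)$. The dual form of the Bogovskii estimate
\cite[Chapter III]{Ga},
\[
\|p_n\|_{L^q(B_L)}\le C\big(\|\nabla p_n\|_{W^{-1,q}(B_L)}+\|p_n\|_{L^1(B_L)}\big),
\]
bounds the pressure. The bounds on $\vJ_n$ and $\vV_n\otimes\vJ_n$ now follow from
\eqref{loc}.
\end{proof}

\subsection{Limit process}

Along a subsequence, $\vr_n\to\vr$ weakly in $L^\gamma_\loc$, and $\vU_n\to\vU$ weakly in
$W^{1,2}_\loc$ and almost everywhere. A bar denotes the weak $L^1_\loc$ limit of the
corresponding composition. Only countably many compositions occur, so we may assume that
all these limits exist.

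We use repeatedly the following consequence of Egorov's theorem.
\begin{equation}\label{eg}
\parbox{0.82\textwidth}{\emph{If $a_n\to a$ weakly in $L^1_\loc$, $v_n\to v$ almost
everywhere, and $a_nv_n$ is bounded in $L^q_\loc$ for some $q>1$, then $a_nv_n\to av$
weakly in $L^1_\loc$.}}
\end{equation}
The sequence $\delta_n\vr_n^2$ is bounded in $L^q_\loc$ and tends to zero locally in
measure, hence in $L^1_\loc$. By Lemma \ref{l:pr} and \eqref{eg}, the limit satisfies
\eqref{P1}, as well as \eqref{P2} with $\Ov p=\Ov{p(\vr)}$ in place of $p(\vr)$.
Moreover, by convexity and \eqref{bound},
\begin{equation}\label{lim}
\Pi\le\Ov\Pi,\qquad\int_{\R^d}\big(\Ov\Pi+\vr|\vw|^2+|\nabla\vw|^2\big)\le C,
\end{equation}
and $\vw\in L^6$ if $d=3$. Thus (a) of Definition \ref{def:pr} holds.

\subsection{Transport of density oscillations}

Our next a im is the inequality \eqref{def} below. The argument is that of \cite{Li},
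\cite{Fe01}. We give the details because of the artificial diffusion and the low
integrability of $\vr_n$.

Fix a smooth concave function $T$ with $T(\xi)=\xi$ for $\xi\le1$ and $T(\xi)=2$ for
$\xi\ge3$. For $M\in\mathbb N$ let $T_M(\xi)=MT(\xi/M)$ and $\Ov{T_M}=\Ov{T_M(\vr)}$.

\smallskip\noindent\emph{Step 1: Effective viscous flux.} We claim that
\begin{equation}\label{evf}
\Ov{pT_M}-\Ov p\;\Ov{T_M}=\nu\big(\Ov{T_M\Div\vV}-\Ov{T_M}\Div\vV\big).
\end{equation}
Let $\zeta\in C^\infty_c(\R^d)$, $b_n=T_M(\vr_n)-\Ov{T_M}$ and
$\psi_n=\Delta^{-1}(\zeta b_n)$. Then $\nabla\psi_n\to0$ locally uniformly, and
$\nabla^2\psi_n$ is bounded in $L^m$ for all $1<m<\infty$. We test \eqref{mom} with
$\zeta\nabla\psi_n$. Two integrations by parts in the viscous term give
\[
\int\zeta^2(p_n-\nu\Div\vU_n)\,b_n=-\int\zeta\,\vV_n\cdot\mathbf h_n+o(1),\qquad
h_n^i=\vJ_n\cdot\nabla\partial_i\psi_n .
\]
By \eqref{A1}, $h_n^i=\Div(\vJ_n\partial_i\psi_n)+k\vr_n\partial_i\psi_n$ tends to zero
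in the sense of distributions. By Lemma \ref{l:pr}, $\mathbf h_n$ and
$\vV_n\cdot\mathbf h_n$ are bounded in $L^{q_1}_\loc$ for some $q_1>1$. The integral on
the right therefore tends to zero by \eqref{eg}, and \eqref{evf} follows.

\smallskip\noindent\emph{Step 2: Amplitude of oscillations.} We have $\Ov p\ge p(\vr)$,
$\Ov{T_M}\le T_M(\vr)$, and
$(\xi^\gamma-\xi_1^\gamma)(T_M(\xi)-T_M(\xi_1))\ge|T_M(\xi)-T_M(\xi_1)|^{\gamma+1}$.
Hence
\begin{equation}\label{mon}
\Ov{pT_M}-\Ov p\;\Ov{T_M}\ge\text{weak-}\!\lim_n|T_M(\vr_n)-T_M(\vr)|^{\gamma+1}\ge0 .
\end{equation}
For a ball $K$, let $X=\limsup_n\|T_M(\vr_n)-T_M(\vr)\|_{L^{\gamma+1}(K)}$. Then
$\|\Ov{T_M}-T_M(\vr)\|_{L^{\gamma+1}(K)}\le X$, and \eqref{evf}, \eqref{mon} give
$X^{\gamma+1}\le CX$. Thus
\begin{equation}\label{osc}
X\le C(K)\quad\text{uniformly in }M .
\end{equation}
The bound on $\vr_n$ in $L^\gamma_\loc$ shows that $\Ov{T_M}$, $\Ov{\vr T_M'}$ and
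$T_M(\vr)$ converge to $\vr$ in $L^1_\loc$ as $M\to\infty$. Since $\gamma+1>2$,
interpolation yields
\begin{equation}\label{L2}
T_M(\vr)-\Ov{T_M}\to0\quad\text{in }L^2_\loc\text{ as }M\to\infty .
\end{equation}

\smallskip\noindent\emph{Step 3: Renormalization.} For $H\in C^2(0,\infty)$, evaluated at
$\vr_n$,
\begin{equation}\label{apren}
\Div(H\vV_n)+(\vr_nH'-H)\Div\vV_n+k\vr_nH'=\ep_n\Delta H-\ep_nH''|\nabla\vr_n|^2 .
\end{equation}
We take $H=T_M$. Since $|T_M''|\le CM^{1-\gamma}P''$, the bound \eqref{bound} gives in
the limit
\[
\Div\big(\Ov{T_M}\vV\big)+G_M+k\,\Ov{\vr T_M'}=\mathfrak m_M,\qquad
G_M=\Ov{(\vr T_M'-T_M)\Div\vV}.
\]
Here $\mathfrak m_M$ is a measure of total variation at most $CM^{1-\gamma}$.

Let $B\in C^1[0,\infty)$ with $B'$ supported in $[0,N]$. We mollify the last equation and
multiply it by $B'$ of the mollification of $\Ov{T_M}$. As $\Ov{T_M}$ is bounded and
$\vV\in W^{1,2}_\loc$, the commutator lemma of DiPerna and Lions \cite{DL} shows that
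\begin{equation}\label{ren2}
\Div(B\vV)+\big(\Ov{T_M}B'-B\big)\Div\vV+B'\big(G_M+k\,\Ov{\vr T_M'}\big)
\end{equation}
is a measure of total variation at most $C\|B'\|_{L^\infty}M^{1-\gamma}$. In
\eqref{ren2}, $B$ and $B'$ are evaluated at $\Ov{T_M}$.

On $K_M=K\cap\{\Ov{T_M}\le N\}$ we have
\[
\|G_M\|_{L^1(K_M)}\le C\limsup_n\big\|T_M(\vr_n)1_{\{\vr_n\ge M\}}\big\|_{L^2(K_M)} .
\]
The function on the right is $O(M^{1-\gamma})$ in $L^1(K_M)$. By \eqref{osc}, the upper
limit of its norms in $L^{\gamma+1}(K_M)$ is bounded uniformly in $M$. Hence
$B'(\Ov{T_M})G_M\to0$ in $L^1_\loc$. Letting $M\to\infty$ in \eqref{ren2}, we obtain
\eqref{ren} for $B$. Adding a multiple of \eqref{P1} gives (c) of Definition
\ref{def:pr}.

\smallskip\noindent\emph{Step 4: The defect.} The function
$L_M(\xi)=\xi\int_1^\xi T_M(s)s^{-2}\,ds$ is convex, is affine for $\xi\ge3M$, and
satisfies $\xi L_M'-L_M=T_M$. It is admissible in \eqref{ren}, as we see by approximating
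it with $L_M(\cdot+\eta)$, $\eta\to0+$. We take $H=L_M$ in \eqref{apren}, let
$n\to\infty$, and subtract \eqref{ren}. By \eqref{evf}, the function
$\fd_M=\Ov{L_M(\vr)}-L_M(\vr)$ satisfies
\[
\Div(\fd_M\vV)+k\fd_M+\frac1\nu\big(\Ov{pT_M}-\Ov p\;\Ov{T_M}\big)
\le\big(T_M(\vr)-\Ov{T_M}\big)(k+\Div\vV).
\]
The third term is non-negative by \eqref{mon}. The right side tends to zero in $L^1_\loc$
by \eqref{L2}. Furthermore,
$0\le\xi\log\xi-L_M(\xi)\le1_{\{\xi\ge M\}}\,\xi\log\xi$, and
\[
\int_{K\cap\{\vr_n\ge M\}}\vr_n\log\vr_n\,(1+|\vV_n|)
\le C\Big(\int_{K\cap\{\vr_n\ge M\}}\vr_n\log^2\vr_n\Big)^{1/2}\to0
\]
as $M\to\infty$, uniformly in $n$. The same estimate holds for $(\vr,\vV)$. We conclude
that
\begin{equation}\label{def}
\Div(\fd\vV)+k\fd\le0\quad\text{in }\mathscr D'(\R^d),\qquad
\fd=\Ov{\vr\log\vr}-\vr\log\vr\ge0 .
\end{equation}

\subsection{Damping of density oscillations}\label{s:damp}

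The boundary conditions for $\vr_n$ have been lost in the limit, and $\fd$ is not known to
be integrable. We first bound $\fd$ and its flux by the relative energy.

\begin{Lemma}\label{l:flux}
Almost everywhere in $\R^d$,
\[
\fd\le Cr^{1-\gamma}\,\Ov\Pi,\qquad
\fd\,|\vU|\le Cr^{\frac{1-\gamma}2}\big(\Ov\Pi+\vr|\vw|^2\big).
\]
\end{Lemma}

\begin{proof}
The defect does not change if we add to $\vr\log\vr$ a function affine in $\vr$. Since
$0\le z\log z-z+1\le C\Pi_1(z)$, the first estimate follows.

For the same reason, $\fd=\Ov{\vr\log z}-\vr\log z$. As $z\log^2z\le C\Pi_1(z)$, for
every $\eta>0$ we have
\[
\vr_n|\log z_n|\le\eta\vr_n+C\eta^{-1}r^{1-\gamma}\Pi_n,
\]
where $\Pi_n=r^\gamma\Pi_1(z_n)$. The same inequality holds for $\vr$. We pass to the
limit, use $\Pi\le\Ov\Pi$, and minimize pointwise over rational $\eta$. This gives
$\fd\le C\big(\vr\,r^{1-\gamma}\,\Ov\Pi\big)^{1/2}$, and so
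\[
\fd\,|\vw|\le Cr^{\frac{1-\gamma}2}\big(\Ov\Pi+\vr|\vw|^2\big).
\]
Finally, $\fd|\vU_*|\le Cr^{(1-\gamma)/2}\,\Ov\Pi$ by the first estimate and
\eqref{decay}.
\end{proof}

We now follow the defect along the orbit of the dilation group. For $\tau\le0$, set
\[
\chi_\tau(y)=\chi(e^{\beta\tau}y),\qquad D(\tau)=\int_{\R^d}\fd\,\chi_\tau\,dy .
\]
On the support of $\chi_\tau$ we have $r\gtrsim e^{\alpha\tau}$, because
$2\beta/(\gamma+1)=\alpha$. Lemma \ref{l:flux} and \eqref{lim} give
\begin{equation}\label{grow}
0\le D(\tau)\le Ce^{-(1-\alpha)\tau}.
\end{equation}
We test \eqref{def} with $\chi_\tau$. Since
$\partial_\tau\chi_\tau=\beta y\cdot\nabla\chi_\tau$, we obtain the damped inequality
\begin{equation}\label{ode}
D'(\tau)+kD(\tau)\le\int_{\R^d}\fd\,\vU\cdot\nabla\chi_\tau
\le Ce^{\beta\tau}e^{-\frac{1-\alpha}2\tau}=Ce^{\alpha\tau}
\qquad\text{for all }\tau\le0 .
\end{equation}
The damping rate exceeds the growth rate in \eqref{grow} by $k-(1-\alpha)=\sigma>0$.
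Hence $e^{k\tau}D(\tau)\to0$ as $\tau\to-\infty$. Integrating \eqref{ode} from $-\infty$,
we find $D(\tau)\le Ce^{\alpha\tau}$. On the other hand, $\chi_\tau=1$ on
$B_{e^{-\beta\tau}}$, and these balls exhaust $\R^d$ as $\tau\to-\infty$. Therefore
$\fd=0$.

By strict convexity of $\xi\log\xi$, the densities converge locally in measure. By Lemma
\ref{l:pr}, they converge strongly in $L^\gamma_\loc$. In particular $\Ov p=p(\vr)$, and
(b) of Definition \ref{def:pr} holds.

It remains to pass to the limit in \eqref{apen}. The left side is weakly lower
semicontinuous. On each ball, the integrals in $\cR$ converge by Lemma \ref{l:pr},
\eqref{eg} and the convergences just proved. Their tails are uniformly small by Lemma
\ref{l:rem}, \eqref{bound} and the decay of $\nabla\vU_*$. This gives (d) and completes
the proof of Theorem \ref{thm:comp}.

\section{Construction of self-similar solutions}\label{sec:cs}

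We prove Theorem \ref{thm:main}. By Theorem \ref{thm:ex} in the Appendix, the approximate
problem with $\vartheta=1$ has a regular solution for every large $n$. Theorem
\ref{thm:comp} then provides a dissipative profile $(\vr,\vU)$.

Define $(\rho,\vu)$ by \eqref{ss}. It is invariant under \eqref{scal}. Given a test
function $\varphi(t,x)$, we test \eqref{P1} and \eqref{P2} with $\varphi(t,t^\beta y)$,
multiply by $t^{k-1}$ and $t^{k+\beta-2}$ respectively, and integrate in $t$. This gives
\eqref{E1}--\eqref{E2} for $t>0$. The renormalized form of \eqref{E1} follows in the same
way from \eqref{ren}, applied to $B(t^{-\alpha}\,\cdot)$.

It remains to study the behavior as $t\to0+$. Let $(\rho_*,\vu_*)$ be the pair generated
by $(r,\vU_*)$ through \eqref{ss}. It coincides with $(\rho_0,\vu_0)$ for
$|x|\ge2R_0t^\beta$, and by \eqref{decay},
\[
\rho_*\le C\rho_0,\qquad|\vu_*|^2\le C\rho_*^{\gamma-1},\qquad
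|\nabla\vu_*|\le C\min\{t^{-1},\rho_0^\gamma\}.
\]
The function $\rho_0^\gamma\approx|x|^{-1/\beta}$ is locally integrable, and
$\int_0^\infty|\nabla\vu_*|^2\,dt\le C\rho_0^\gamma$. Hence $(\rho_*,\vu_*)$ has the
integrability asserted in the theorem, and it satisfies \eqref{init} by dominated
convergence.

By scaling,
\begin{equation}\label{rate}
\int_{\R^d}\Big[\frac12\rho|\vu-\vu_*|^2+\rho_*^\gamma\,\Pi_1\Big(\frac\rho{\rho_*}\Big)
\Big](t,x)\,dx=t^\sigma\cE .
\end{equation}
For every $\eta>0$ we have $|z-1|^\gamma\le\eta+C_\eta\Pi_1(z)$. Consequently,
\[
\int_K|\rho-\rho_*|^\gamma\le C\eta\int_K\rho_0^\gamma+C_\eta t^\sigma\cE .
\]
Similarly, $(\sqrt z-1)^2\le C\Pi_1(z)$ and \eqref{rate} give
\[
\int_{\R^d}\big|\sqrt\rho\,\vu-\sqrt{\rho_*}\,\vu_*\big|^2\le Ct^\sigma\cE .
\]
These estimates prove \eqref{init} and the two bounds in $L^\infty(0,T)$.

Finally, $\int_{B_L}|\vw|^2\le CL^2\log^2(2+L)$ for $L\ge1$. For $d=3$ this follows from
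$\vw\in L^6$. For $d=2$ it follows from Poincar\'e's inequality, since the means of $\vw$
over $B_L$ and $B_{2L}$ differ by at most $C\|\nabla\vw\|_{L^2}$. Thus, for $0<t\le T$,
\[
\|(\vu-\vu_*)(t)\|^2_{W^{1,2}(K)}\le Ct^{\sigma-1}\log^2(2+1/t),
\]
which is integrable on $(0,T)$. Theorem \ref{thm:main} is proved.

\section{Regularity of profiles}\label{sec:reg}

We prove Theorem \ref{thm:reg} by adapting the bootstrap argument of Lions
\cite[Chapter 6]{Li} for steady flows. Let $F=p(\vr)-\nu\Div\vU$. As in \eqref{mom},
\begin{equation}\label{F}
\begin{gathered}
\Div\bS(\nabla\vU)=\nabla p(\vr)+\Div(\vr\vV\otimes\vV)-\vf,\\
\Delta F=\Div\big(\vf-\Div(\vr\vV\otimes\vV)\big),
\end{gathered}
\end{equation}
where $|\vf|\lesssim\vr(1+|\vV|)$ locally.

Let $B$ be admissible in \eqref{ren}, with $B\ge0$ and $B'\ge0$, and suppose that
$b(\xi)=\xi B'(\xi)-B(\xi)\ge0$. Since $\nu\Div\vV=p(\vr)-F-\nu d\beta$, every
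non-negative $\varphi\in C^1_c(\R^d)$ satisfies
\begin{equation}\label{reg}
\int\varphi\,b(\vr)p(\vr)\le\int\varphi\,b(\vr)\big(|F|+\nu d\beta\big)
+\nu\int B(\vr)|\vV||\nabla\varphi| .
\end{equation}
Below, $\zeta\in C_c^\infty(\R^d)$ and $0\le\zeta\le1$.

\smallskip\noindent\emph{Step 1: Gain of integrability.} Suppose that
$\vr(1+|\vV|^2)\in L^q_\loc$ for some $q>1$. Then $F\in L^q_\loc$ by \eqref{F}. In
\eqref{reg} we take
\[
\varphi=\zeta^q,\qquad b(\xi)=\big(\min\{\xi,M\}^{\gamma(q-1)}-1\big)_+,\qquad
B(\xi)=\xi\int_1^\xi b(s)s^{-2}\,ds .
\]
Then $B(\xi)\le\xi b(\xi)$ and $b^{q/(q-1)}\le bp$. By H\"older's inequality, the finite
quantity $X=\int\zeta^qb(\vr)p(\vr)$ satisfies $X\le CX^{1-1/q}$, with $C$ independent of
$M$. Letting $M\to\infty$, we obtain $\vr\in L^{\gamma q}_\loc$. Interior regularity for
the Lam\'e system in \eqref{F} then gives $\vU\in W^{1,q}_\loc$.

\smallskip\noindent\emph{Step 2: Iteration.} Under the hypotheses of the theorem,
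Sobolev's inequality shows that Step 1 applies with some $q>1$. If $q\ge d$, or if $d=2$,
we can repeat it with any $q_1<\gamma q$. If $d=3$ and $q<3$, we can repeat it with
\[
\frac1{q_1}=\frac1{\gamma q}+\frac13\quad(q<2),\qquad
\frac1{q_1}=\frac1{\gamma q}+\frac2q-\frac23\quad(2\le q<3).
\]
Since $\gamma>3$, in both cases
$\frac1q-\frac1{q_1}\ge\frac16-\frac1{2\gamma}>0$. Hence $\vr$ and $\nabla\vU$ belong to
$L^q_\loc$ for all finite $q$, and $\vV$ is locally bounded.

\smallskip\noindent\emph{Step 3: Boundedness of the density.} Now
$\Div(\vr\vV\otimes\vV)=\vr\vV\cdot\nabla\vV-k\vr\vV$ belongs to every $L^q_\loc$ with
$q<\infty$. By \eqref{F}, $F$ is locally bounded. By approximation, \eqref{reg} holds for
$B(\xi)=\xi^m$, $m\ge2$. The choice $\varphi=\zeta^{(m+\gamma)/\gamma}$ gives
\[
\int\big(\zeta^{1/\gamma}\vr\big)^{m+\gamma}\le C\int\big(\zeta^{1/\gamma}\vr\big)^m,
\]
with $C$ independent of $m$. Iterating, we find
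$\|\zeta^{1/\gamma}\vr\|_{L^\infty}\le C^{1/\gamma}$. This proves Theorem \ref{thm:reg}.

\appendix

\section{Existence of solutions to the approximate problem}

\begin{Theorem}\label{thm:ex}
For $\delta=\delta_n$ and $\vartheta=1$, the problem \eqref{A1}--\eqref{A2} has a regular
solution.
\end{Theorem}

\begin{proof}
Here the constants may depend on $n$. Let $\mathcal X$ be the space of $C^1$ vector fields
on $\Ov{B_n}$ that vanish on the boundary. For $\vw\in\mathcal X$ and $\vV=\vV_*+\vw$, the
linear problem \eqref{A1} reads
\[
\int_{B_n}\big[(\ep\nabla\vr-\vr\vV)\cdot\nabla\varphi+k\vr\varphi\big]
=\int_{\partial B_n}jr\varphi\qquad\text{for all }\varphi\in W^{1,2}(B_n).
\]
Its adjoint is the Neumann problem for $-\ep\Delta-\vV\cdot\nabla+k$, which obeys the
maximum principle because $k>0$. By the Fredholm alternative and duality, there is a
unique solution $\vr$, and $\vr\ge0$. Taking $\varphi=1$ gives
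$k\int_{B_n}\vr=\int_{\partial B_n}jr$. By elliptic regularity, the map $\vw\mapsto\vr$ is
continuous, and bounded on bounded sets, from $\mathcal X$ to $W^{2,q}(B_n)$ for every
finite $q$.

The strong maximum principle gives $\vr>0$ in $B_n$. At a boundary zero we would have
$\ep\partial_\vn\vr=jr>0$, which contradicts $\vr\ge0$. Thus $\vr>0$ on $\Ov{B_n}$.

Let $\mathcal K\vw$ be the solution, vanishing on $\partial B_n$, of the Lam\'e system
\[
\Div\bS(\nabla\mathcal K\vw)=\vJ\cdot\nabla\vU+(\beta-1)\vr\vU
+\nabla\big(p(\vr)+\delta\vr^2\big)-\Div\bS(\nabla\vU_*).
\]
The right side is bounded, so $\mathcal K\vw\in W^{2,q}(B_n)$ for all finite $q$. The map
$\mathcal K:\mathcal X\to\mathcal X$ is continuous and compact. By Schaefer's fixed point
theorem, it suffices to bound in $\mathcal X$ the solutions of
$\vw=\vartheta\mathcal K\vw$ with $\vartheta\in(0,1]$.

These are regular solutions of \eqref{A1}--\eqref{A2}. Theorem \ref{thm:bound} therefore
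bounds $\vV$ in $W^{1,2}\subset L^6$. The $W^{1,6}$ estimate for the Neumann problem gives
\[
\|\vr\|_{W^{1,6}}\le C\big(1+\|\vr\vV\|_{L^6}+\|\vr\|_{L^6}\big)
\le C\big(1+\|\vr\|_{L^\infty}\big).
\]
The embedding $W^{1,6}\subset L^\infty$ is compact and the mass is fixed. Hence $\vr$ is
bounded in $W^{1,6}$, and $\vJ$ in $L^6$. The Lam\'e system now bounds $\vw$ in
$W^{2,3/2}\subset W^{1,3}$, and then in $W^{2,2}\subset W^{1,6}\cap L^\infty$. It follows
that $\vr$ is bounded in $W^{1,q}$ for all finite $q$. One more application of the
estimate for the Lam\'e system bounds $\vw$ in $W^{2,4}\subset C^1(\Ov{B_n})$.
\end{proof}

\end{document}
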